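\documentclass[article,oneside,reqno]{memoir}
\usepackage{amsmath,amsthm,amssymb}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\init}{in}
\numberwithin{equation}{chapter}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\begin{document}
\title{K-Stability and the Ample Cone of a Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
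\maketitle

\begin{abstract}
We study how K-stability of a smooth surface depends on its polarisation. On every smooth cubic surface we find an algebraic arc of ample classes $L_u$ that are K-semistable exactly when $u=0$ or $1/u$ is an integer. It follows that no finite system of polynomial inequalities decides K-stability, or the existence of constant scalar curvature K\"ahler (cscK) metrics, on a del Pezzo surface of degree at most three. In the opposite direction, when $K_X$ is nef we prove that $L+sK_X$ contains a cscK metric for every K-semistable $L$ and every $s>0$, and that the ample cscK classes form a contractible cone. We also find a real ample class on a del Pezzo surface of degree two that is K-stable and contains no cscK metric.
\end{abstract}

\chapter{Introduction}

K-stability is the algebraic counterpart of the existence of a cscK metric. Building on work of Chen--Cheng and Li \cite{Li}, this has recently been made into a theorem by Boucksom--Jonsson \cite{BJ3}, Darvas--Zhang \cite{DZ} and Trusiani \cite{Tr}: a polarised manifold $(X,L)$ with finite automorphism group has a cscK metric if and only if it is uniformly K-stable. What these results do not tell us is which polarisations of a given manifold are stable.

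For surfaces this problem was taken up by Panov and Ross \cite{PR}. They worked with slope stability, showed that it can be tested with divisors, and showed that an exceptional divisor of genus at least two makes some polarisation unstable. The case of del Pezzo surfaces has received particular attention. Dervan \cite{De} and Cheltsov--Martinez-Garcia \cite{CM1,CM2} found regions of stable and of unstable polarisations. Zhang--Zhou \cite{ZZ} proved that special test configurations suffice when $K_X.L<0$ and $3K_X^2\,L^2>2(K_X.L)^2$.

One would hope for an answer in the style of the Nakai--Moishezon criterion. On a del Pezzo surface the ample cone is cut out by finitely many lines, and it is reasonable to expect finitely many polynomial inequalities to cut out the stable classes. Finite semialgebraic chamber structures do exist when one varies the coefficients of a log Fano pair \cite{LZ}. Our main result is that this expectation fails for the cubic surface.

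\begin{thm}\label{thm:cubic}
Let $X$ be any smooth cubic surface. There is a semialgebraic arc of real ample classes $L_u$, $0\le u\le u_0$, with the following properties.
\begin{enumerate}
\item If $u=0$ or $1/u\in\ZZ$ then $L_u$ is a limit of rational classes containing cscK metrics. In particular it is K-semistable.
\item For every other $u$ the class $L_u$ is K-unstable.
\end{enumerate}
Moreover no semialgebraic set has as its rational points precisely the K-semistable polarisations of $X$, or precisely the K-stable ones, or precisely the cscK ones.
\end{thm}

\begin{cor}\label{cor:blowups}
Let $X'$ be a del Pezzo surface of degree at most three, or the blowup of $\PP^2$ at six or more general points. Then neither the cone of cscK classes nor the cone of K-semistable classes of $X'$ is semialgebraic. Indeed neither is definable in any o-minimal structure.
\end{cor}

The classes $L_{1/k}$ converge in the interior of the ample cone, so the failure is local. It comes from an infinite sequence of toric degenerations of $X$, each of which has vanishing Futaki invariant at one point of the arc.

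When the canonical class is nef, the stable classes have a simple shape. In Section \ref{sec:stability} we attach to each ample class a number $\gamma(L)\ge0$, with $\gamma(L)\le1$ exactly when $L$ is K-semistable.

\begin{thm}\label{thm:minimal}
Let $X$ be a smooth projective surface with $K_X$ nef, and let $L$ be a real ample class. Then $(L+sK_X)^2\,\gamma(L+sK_X)$ is a non-increasing function of $s\ge0$. Consequently:
\begin{enumerate}
\item If $L$ is K-semistable then $L+sK_X$ contains a cscK metric for every $s>0$.
\item The set of ample cscK classes is the interior of the set of K-semistable classes, and is contractible.
\end{enumerate}
\end{thm}

Thus, although the unstable polarisations of \cite{PR} occur on many minimal surfaces, the existence of a cscK metric is never lost as the class moves along the K\"ahler--Ricci flow. Existence for large $s$ was known, in all dimensions \cite{JSS,SD2}.

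The method of Theorem \ref{thm:cubic} also applies in degree two, where the toric degenerations accumulate at an irrational polygon. This has the following consequence for K-stability of K\"ahler classes, as introduced in \cite{DR,SD1}.

\begin{thm}\label{thm:two}
A general del Pezzo surface of degree two has a real ample class that is K-stable and contains no cscK metric.
\end{thm}

The class here is irrational. For integral classes, J.~Liu \cite{Liu} has given a K-polystable fivefold with no cscK metric; see also \cite{TZ}.

Infinite sequences of toric degenerations of the kind we use are familiar from Hacking--Prokhorov \cite{HP}, from the staircases of symplectic geometry \cite{MS,CHMP}, and from the nodal cubic example of Liu--Xu--Zhuang \cite{LXZ}. Our bound for the Donaldson--Futaki invariant uses concave transforms \cite{BC,WN} in the manner of Sz\'ekelyhidi \cite{Sz}, together with Donaldson's toric functional \cite{Do}. Wall-crossing near a \emph{smooth} cscK degeneration has been studied by Sektnan--Tipler \cite{ST}. Our degenerations are singular, and we obtain the nearby cscK metrics by an algebraic argument.

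We do not determine the whole cscK cone of a cubic surface, and the construction says nothing in higher degree.

\begin{question}
Is the cone of cscK classes on a del Pezzo surface of degree four or five semialgebraic?
\end{question}

Section \ref{sec:stability} recalls what we need about K-stability, and Theorem \ref{thm:minimal} is proved in Section \ref{sec:minimal}. The toric degenerations are constructed in Section \ref{sec:toric} and used in Section \ref{sec:polygons} to estimate the Donaldson--Futaki invariant. The unstable half of Theorem \ref{thm:cubic} is proved in Section \ref{sec:arc} and the stable half in Section \ref{sec:stable}. Section \ref{sec:two} contains the proof of Theorem \ref{thm:two}.

\subsection{Terminology}
All varieties are complex. A \emph{polarisation} is an ample $\QQ$-divisor, and a \emph{real ample class} is a point of the ample cone in $N^1(X)\otimes\RR$. Pullbacks are omitted from the notation. As in \cite{PR}, the slope of a polarised surface is $\mu=-K_X.L/L^2$. When we write $H^0(NL)$, the integer $N$ is assumed to be sufficiently divisible.

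\chapter{K-stability}\label{sec:stability}

We refer to \cite{BHJ,BJ2} for the material in this section. Throughout, $X$ is a smooth projective surface carrying no non-zero holomorphic vector field with a zero. This holds for all the surfaces in the Introduction.

A test configuration for a polarisation $L$ is the same as a finitely generated, decreasing, multiplicative filtration $\cF^\lambda H^0(NL)$. Write $h^0(NL)=a_0N^2+a_1N+O(1)$, and let $b_0N^3+b_1N^2+O(N)$ be the sum of the jumping numbers of $\cF$ on $H^0(NL)$. The Donaldson--Futaki invariant is
\[\DF(\cF)=2(a_1b_0-a_0b_1)/a_0^2.\]
The jumping numbers divided by $N$ have a limiting distribution, the Duistermaat--Heckman measure. We write $J(\cF)$ for the maximum of its support minus its mean. The pair $(X,L)$ is \emph{uniformly K-stable} if $\DF\ge cJ$ for some $c>0$.

Now let $L$ be a real ample class. A \emph{divisorial measure} is a probability measure $\nu=\sum m_i\delta_{v_i}$, where $v_0$ is the trivial valuation and $v_i=c_i\ord_{E_i}$ for $i\ge 1$, with $c_i>0$ and $E_i$ a prime divisor on a smooth model $Y\to X$. Given real numbers $\mathbf t=(t_i)$, let $D_t$ be the least effective $\RR$-divisor on $Y$ whose coefficient along each $E_i$ is at least $(t-t_i)/c_i$. Put
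\[S_L(\mathbf t)=t_0-\int_{-\infty}^{t_0}\Big(1-\frac{\vol(L-D_t)}{L^2}\Big)dt.\]
This is a concave function of $\mathbf t$. The energy, entropy and $\beta$-invariant of $\nu$ are
\[\|\nu\|_L=\max_{\mathbf t}\Big(S_L(\mathbf t)-\sum m_it_i\Big),\qquad \Ent(\nu)=\sum m_iA_X(v_i),\]
\[\beta(\nu)=\Ent(\nu)+\nabla\|\nu\|_L .\]
Here $A_X$ is the log discrepancy and $\nabla$ is the derivative with respect to $L$ in the direction $K_X$. Locally uniformly in $L$ there are bounds
\begin{equation}\label{eq:bounds}
\big|\nabla\|\nu\|_L\big|\le C\|\nu\|_L\quad\text{and}\quad \|\nu\|_L\le C\Ent(\nu).
\end{equation}

\begin{defn}
With $\nu$ running over the divisorial measures other than $\delta_{v_0}$, set
\[\sigma(L)=\inf\frac{\beta(\nu)}{\|\nu\|_L},\qquad \gamma(L)=\sup\frac{\max(0,-\nabla\|\nu\|_L)}{\Ent(\nu)}.\]
We call $L$ \emph{K-semistable} if $\sigma(L)\ge0$, and \emph{K-unstable} otherwise.
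\end{defn}

By \eqref{eq:bounds}, $\gamma$ is locally bounded, $\sigma\ge0$ is equivalent to $\gamma\le1$, and $\sigma>0$ is equivalent to $\gamma<1$. We shall use the following results.

\begin{enumerate}
\item[(K1)] The function $\sigma$ is continuous on the ample cone \cite{BJ2}.
\item[(K2)] A test configuration has a Monge--Amp\`ere measure $\nu$, which is divisorial and satisfies $\beta(\nu)\le\DF$ and $\|\nu\|_L\le 2J$. Its potential $\varphi$, normalised to have supremum zero, satisfies $J\le-\int\varphi\,d\nu$ \cite{BHJ,BJ2}.
\item[(K3)] For rational $L$, the inequality $\sigma(L)\ge0$ is equivalent to K-semistability in the usual sense. The inequality $\sigma(L)>0$ is equivalent both to uniform K-stability and to the existence of a cscK metric \cite{Li,BJ3,Tr}.
\item[(K4)] A real ample class with $\sigma>0$ contains a cscK metric \cite{MW}, and the set of cscK classes is open \cite{LS}.
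\end{enumerate}

In particular an ample class that is a limit of cscK classes is K-semistable. The next lemma says that a test configuration which moves only a small part of the volume has large Donaldson--Futaki invariant.

\begin{lem}\label{lem:small}
There are constants $c_0,C_0>0$, locally uniform in $L$, with the following property. Suppose that all jumping numbers of $\cF$ are at most $0$, and that $\liminf\dim\cF^0H^0(NL)/h^0(NL)\ge1-\delta$. Then
\[\DF(\cF)\ge(c_0\delta^{-1/2}-C_0)J(\cF).\]
\end{lem}

\begin{proof}
Let $v$ be a non-trivial divisorial valuation with pseudoeffective threshold $T$. Since $X$ is a surface, the vanishing orders along $v$ are distributed on $[0,T]$ with concave density (the width of an Okounkov body). So the interval $[0,x]$ has mass at least $(x/T)^2$. Every section in $\cF^0H^0(NL)$ has $v\ge-N\varphi(v)$. Hence
\[-\varphi(v)\le\delta^{1/2}T\le\delta^{1/2}A_X(v)/c_0,\]
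where $c_0$ is a lower bound for the $\alpha$-invariant. By (K2) we get $\Ent(\nu)\ge c_0\delta^{-1/2}J$, and the lemma follows from \eqref{eq:bounds}.
\end{proof}

\chapter{Polarisations of minimal surfaces}\label{sec:minimal}

In this section we prove Theorem \ref{thm:minimal}. The idea is to move the polarisation while keeping the divisors $D_t$ fixed, and to let the measure change. We write $K=K_X$.

Let $P_t$ be the positive part of the Zariski decomposition of $L-D_t$ if this class is big, and put $P_t=0$ otherwise. Let $R_t=\sum A_X(E)E$, summed over the components of $D_t$. The volume of $L-D_t$ is $P_t^2$, and on the big cone its differential is $2P_t$. Every $\mathbf t$ determines a divisorial measure $\nu$ with $m_i=\partial S_L/\partial t_i$, and every divisorial measure arises in this way from a point at which the maximum defining $\|\nu\|_L$ is attained. Differentiating $S_L$ at that point gives
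\begin{equation}\label{eq:eg}
\Ent(\nu)=\frac{2e}{L^2},\qquad\nabla\|\nu\|_L=\frac{2g}{(L^2)^2},
\end{equation}
where
\[e=\int_{-\infty}^{t_0}R_t.P_t\,dt,\qquad g=\int_{-\infty}^{t_0}\big((L^2)\,K.P_t-(K.L)\,P_t^2\big)\,dt.\]

\begin{lem}\label{lem:monotone}
Suppose $K$ is nef. Fix the $v_i$ and $\mathbf t$, and replace $L$ by $L_s=L+sK$. Then $e$ and $g$ are non-decreasing functions of $s$.
\end{lem}

\begin{proof}
We show that both integrands are non-decreasing. Fix $t$ and write $P$ for the positive part of $L_s-D_t$. Until this class becomes big both integrands vanish. As it becomes big $P^2$ starts from zero, so both have non-negative one-sided limits.

From then on $P$ is continuous and piecewise affine in $s$. On an interval where the negative part has fixed support $\bigcup\Gamma_i$, the derivative of $P$ is the class $\hat K=K+\sum k_i\Gamma_i$ that is orthogonal to every $\Gamma_i$. The intersection matrix of the $\Gamma_i$ is negative definite and $K.\Gamma_i\ge0$, so each $k_i\ge0$. Thus $\hat K$ is nef, $K.\hat K\ge K^2\ge0$ and $\hat K.P=K.P$. The derivative of the first integrand is $R_t.\hat K\ge0$. That of the second is
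\[2(K.L_s)(K.P)+(L_s^2)\,K.\hat K-(K^2)P^2-2(K.L_s)(\hat K.P)\ \ge\ K^2\,(L_s^2-P^2)\ \ge\ 0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
Take a divisorial measure for $L_s$ and a corresponding $\mathbf t$. By Lemma \ref{lem:monotone}, and by \eqref{eq:eg} applied to $L$,
\[g(s)\ \ge\ g(0)\ \ge\ -\gamma(L)\,L^2\,e(0)\ \ge\ -\gamma(L)\,L^2\,e(s).\]
Using \eqref{eq:eg} for $L_s$ we conclude that $L_s^2\,\gamma(L_s)\le L^2\,\gamma(L)$. Since $L$ is arbitrary this is the required monotonicity.

If $K\equiv0$ then $\gamma=0$ and every class is cscK. Otherwise $L_s^2$ increases strictly to infinity. So $\gamma(L)\le1$ implies $\gamma(L_s)<1$ for $s>0$, and (1) follows from (K4). If $L$ is interior to the K-semistable set then $L-sK$ is K-semistable for small $s>0$, so $L$ is cscK by (1). The converse holds by openness.

Finally, a sphere in the set of cscK classes bounds a disc in the ample cone. Translation by $sK$ keeps the sphere inside the cscK set, and for large $s$ it carries the whole disc into $\{\gamma<1\}$. So this open set is non-empty and all its homotopy groups vanish, and hence it is contractible.
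\end{proof}

\chapter{Toric degenerations}\label{sec:toric}

From now on $m$ is $4$ or $5$. We take $X$ to be a del Pezzo surface of degree $7-m$, obtained by blowing up $\PP^1\times\PP^1$ at $p_0=(\infty,\infty)$ and at points $p_i=(x_i,y_i)\in\CC^2$ for $1\le i\le m$. The $x_i$ are distinct because $X$ is del Pezzo. We assume that $p_1,\dots,p_m$ lie on a curve $g=0$ with
\begin{equation}\label{eq:g}
g=xy+1+q_1x+\dots+q_{m-2}x^{m-2}.
\end{equation}
This curve is smooth and irreducible, and each $x_i\ne0$. After rescaling $x$ and $y$ we may also assume that $Q(x)=\prod(1-x/x_i)$ is monic.

\begin{rmk}\label{rmk:every}
Five general points lie on a curve $(x-x_0)y+q(x)=0$ with $q$ a cubic and $q(x_0)\neq0$. So \eqref{eq:g} can be arranged on a general surface of degree two.

It can be arranged on \emph{every} smooth cubic surface. Choose three coplanar lines $E_0,E',E''$ that are not concurrent, which is possible because at most $18$ of the $45$ tritangent planes give Eckardt points. Blow down to $\PP^1\times\PP^1$ so that $E_0$ maps to $p_0$ and $E'$ to $\{y=\infty\}$. Then $E''$ maps to an irreducible curve through all the $p_i$ whose equation is a combination of $xy,y,x^2,x,1$. The coefficient of $xy$ is non-zero as the three lines are not concurrent. A translation of $x$ and a rescaling of $y$ now give \eqref{eq:g}.
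\end{rmk}

Let $I\subset\CC[x,y]$ be the ideal of $p_1,\dots,p_m$. Our aim is to compute the initial ideals of its powers for an infinite sequence of monomial orders.

Put $d_k=1$ for $k$ even and $d_k=m$ for $k$ odd, and define integers $n_k$ by
\[n_{-2}=-1,\qquad n_{-1}=0,\qquad n_{k-1}+n_{k+1}=d_kn_k.\]
Then $n_0=n_1=1$ and $n_{k-2}+n_{k+2}=(m-2)n_k$, so $n_k>0$ for $k\ge0$. The recursion preserves the identity
\begin{equation}\label{eq:markov}
d_kn_k^2+d_{k-1}n_{k-1}^2-m\,n_kn_{k-1}=1.
\end{equation}
For $k\ge1$ set
\[r_k=\frac{n_{k+1}}{n_{k-1}},\qquad s_k=1+r_k=\frac{d_kn_k}{n_{k-1}},\qquad t_k=\frac m{s_k}=\frac{d_{k-1}n_{k-1}}{n_k}.\]
One checks that
\begin{equation}\label{eq:next}
s_ks_{k+1}=m\,r_k.
\end{equation}
Hence $r_k$ decreases strictly from $r_1=m-1$ to the larger root $r_\infty$ of $r+1/r=m-2$. We put $r_0=\infty$ and $s_\infty=1+r_\infty$. For $m=4$ we have $s_k=2(1+1/k)$, and for $m=5$ we have $r_\infty=(3+\sqrt5)/2$. In both cases $r_\infty\ge m-3$.

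The \emph{$r$-degree} of $x^{\alpha_1}y^{\alpha_2}$ is $\alpha_1+r\alpha_2$. The part of a polynomial of highest $r$-degree is its \emph{leading form}, and this notion extends multiplicatively to rational functions. We ignore non-zero constant factors.

\begin{lem}\label{lem:curves}
There are polynomials $C_k\in I^{n_k}$, for $k\ge0$, such that whenever $k\ge1$ and $r_k<r<r_{k-1}$ the leading forms of $C_{k-1}$ and $C_k$ are $x^{s_kn_{k-1}}$ and $y^{t_kn_k}$ respectively.
\end{lem}

\begin{proof}
We use a recursion of rank two cluster type \cite{FZ}. For $k$ even let $Q_k(z)=1-z$. For $k=-1,1,3,\dots$ let $Q_k(z)$ be alternately $Q(z)$ and $z^mQ(1/z)$. Thus $Q_k$ has degree $d_k$ and $Q_k(0)=1$. Define rational functions by
\[z_{-2}=g,\qquad z_{-1}=x,\qquad z_{k-1}z_{k+1}=Q_k(z_k).\]
Then $z_0=Q(x)/g$ and $z_1=(g-Q(x))/(xg)$, and $x$ divides $g-Q(x)$. So $z_{-2},\dots,z_1$ lie in the ring $\mathcal A=\bigcup_ng^{-n}I^n$. By induction $z_k$ has a pole of order exactly $n_k$ along $g=0$, and in particular is not zero.

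We claim that $z_{k+2}$ is a polynomial in the four preceding terms. For $k$ odd this follows from
\[z_{k+2}=\frac{1-Q_k(z_k)}{z_k}-z_{k-2}z_{k+1}.\]
For $k$ even we have
\[z_kz_{k-2}z_{k+1}^m=z_{k+1}^mQ_{k-1}\Big(\frac{1-z_k}{z_{k+1}}\Big).\]
The right side is a polynomial in $z_k$ and $z_{k+1}$ that is congruent to $Q_{k+1}(z_{k+1})$ modulo $z_k$. Dividing by $z_k$ proves the claim. Thus every $z_k$ lies in $\mathcal A$. As $g$ vanishes simply at each $p_i$, it follows that $C_k=g^{n_k}z_k$ belongs to $I^{n_k}$.

Now let $r_k<r<r_{k-1}$. Since $r>m-3$, the leading form of $g$ is $xy$. The monomials $M_j=x^{n_{j+2}}y^{-n_j}$ satisfy $M_{-2}=xy$, $M_{-1}=x$ and $M_{j-1}M_{j+1}=M_j^{d_j}$. They have positive $r$-degree for $j\le k-2$, so by induction $M_j$ is the leading form of $z_j$ for $j\le k-1$. On the other hand $M_{k-1}$ has negative $r$-degree, so $Q_{k-1}(z_{k-1})$ has leading form $1$, and $z_k$ has leading form $M_{k-2}^{-1}$. Multiplying by the appropriate powers of $xy$ gives the statement.
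\end{proof}

The \emph{$k$th order} on monomials compares first the $r_k$-degree and then the exponent of $y$. On any given polynomial it picks out the same leading term as the $r$-degree for $r$ slightly larger than $r_k$.

\begin{prop}\label{prop:initial}
Let $N$ be divisible by $n_{k-1}n_k$. In the $k$th order, the monomials of $\init(I^N)$ are those with $\alpha_1/s_k+\alpha_2/t_k\ge N$.
\end{prop}

\begin{proof}
The colength of $I^N$ is $mN(N+1)/2$. The triangle below the stated line has area $mN^2/2$, and by Lemma \ref{lem:curves} the two ends of its hypotenuse lie in $\init(I^N)$. Suppose that a monomial strictly below the line did too. Taking products of these three monomials, we would find that $I^{NM}$ has colength at most $cM^2$ for large $M$, with $c<mN^2/2$. This is false.

It remains to count the lattice points strictly below the line. By \eqref{eq:markov} the integers $d_kn_k^2$ and $d_{k-1}n_{k-1}^2$ are coprime, so the hypotenuse has lattice length
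\[\frac N{n_{k-1}n_k}=N(s_k+t_k-m).\]
By Pick's formula the number of points is $mN^2/2+mN/2$, which is the colength.
\end{proof}

Fix a small rational $\eps>0$, to be chosen in Section \ref{sec:arc}. We work in the plane of classes
\begin{equation}\label{eq:plane}
L=\mathcal O(a,1)-bE_0-\eps(E_1+\dots+E_m),\qquad \tfrac12<a<8,\quad 0<b<10\eps,
\end{equation}
where $E_i$ lies over $p_i$. These classes are ample when $\eps$ is small.

For $s_\infty\le s\le s_1$ and $t=m/s$, let $\Pi(s)$ be the hexagon
\[0\le\alpha_1\le a,\qquad0\le\alpha_2\le1,\qquad\alpha_1+\alpha_2\le a+1-b,\qquad\frac{\alpha_1}s+\frac{\alpha_2}t\ge\eps.\]
The side given by the last inequality will be called the \emph{cut}. We give the cut a uniform measure of total mass $\eps(s+t-m)$, and give the other sides their lattice measure. Call the resulting boundary measure $dl$. For $s=s_k$ it is the lattice measure on the whole boundary, while for $s=s_\infty$ the cut has mass zero. For every $s$ the area is $L^2/2$ and the boundary has mass $-K_X.L$.

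\begin{cor}\label{cor:polygon}
If $L$ is rational, the leading exponents of $H^0(NL)$ in the $k$th order are exactly the lattice points of $N\Pi(s_k)$.
\end{cor}

\begin{proof}
The sections of $NL$ are the elements of $I^{N\eps}$ whose exponents, divided by $N$, satisfy the first three conditions defining $\Pi(s_k)$. So one inclusion is Proposition \ref{prop:initial}. Conversely, a monomial in $N\Pi(s_k)$ is congruent modulo $I^{N\eps}$ to a combination of smaller monomials lying below the cut. The difference is a section with the required leading term.
\end{proof}

\chapter{Reduction to concave functions}\label{sec:polygons}

For a function $f$ on $\Pi=\Pi(s)$, Donaldson's functional \cite{Do} is
\[\cL(f)=\frac1{|\Pi|}\Big(2\mu\int_\Pi f\,d\alpha-\int_{\partial\Pi}f\,dl\Big).\]
It vanishes on constants. In this section we bound the Donaldson--Futaki invariant from below by $\cL$, and show that $\cL$ is coercive modulo linear functions.

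Let $\cF$ be a test configuration for a rational $L$ as in \eqref{eq:plane}, and take $\Pi=\Pi(s_k)$. For a lattice point $\alpha\in N\Pi$, let $G_N(\alpha)$ be the largest $\lambda$ such that $\alpha$ is the leading exponent of an element of $\cF^\lambda H^0(NL)$. These numbers are the jumping numbers of $\cF$, and they are superadditive in $(N,\alpha)$. The \emph{concave transform} of $\cF$ is the least upper semicontinuous concave function $f$ on $\Pi$ with $Nf(\alpha/N)\ge G_N(\alpha)$ for all $N$ and $\alpha$. It is bounded, and it is continuous because $\Pi$ is a polygon. By \cite{BC,WN}, it pushes the normalised area measure forward to the Duistermaat--Heckman measure.

For rational $c$, let $\cF\wedge c$ be the test configuration obtained by replacing $\cF^\lambda H^0(NL)$ by zero when $\lambda>Nc$. We write $f\wedge c=\min(f,c)$.

\begin{prop}\label{prop:lower}
We have
\[\DF(\cF)-\cL(f)\ \ge\ \DF(\cF\wedge c)-\cL(f\wedge c)\ \ge\ 0.\]
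\end{prop}

\begin{proof}
We first check that for any continuous concave $f$,
\begin{equation}\label{eq:EM}
\sum_{\alpha\in N\Pi\cap\ZZ^2}f(\alpha/N)=N^2\int_\Pi f\,d\alpha+\frac N2\int_{\partial\Pi}f\,dl+o(N).
\end{equation}
Fix a unimodular triangulation of a multiple of $\Pi$, and subdivide it regularly to obtain one of $N\Pi$. The piecewise linear interpolant of $f$ lies below $f$, which gives the inequality $\le$. For the other inequality let $\chi_\alpha$ be the hat functions, so that $\int f=\sum\int f\chi_\alpha$. All but $O(N)$ of them are symmetric about $\alpha/N$, and for these $N^2\int f\chi_\alpha\le f(\alpha/N)$ by concavity. For each of the others, replacing $f$ by $f(\alpha/N)$ changes $N^2\int f\chi_\alpha$ by $o(1)$. This proves \eqref{eq:EM}.

Since $b_0=\int_\Pi f$, we deduce that
\[\DF(\cF)-\cL(f)=\frac2{|\Pi|}\lim_{N\to\infty}\frac1{N^2}\sum_\alpha\big(Nf(\alpha/N)-G_N(\alpha)\big).\]
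The same formula holds for $\cF\wedge c$, with both $Nf$ and $G_N$ truncated at $Nc$. Truncation leaves each term non-negative and does not increase it.
\end{proof}

\begin{lem}\label{lem:coercive}
There is a constant $c_1>0$ such that the following holds for all sufficiently small $\eps$ and all $a,b,s$ as above. If $h\ge0$ is a continuous convex function on $\Pi(s)$ vanishing at the point $(a/2,1/2)$, then
\[2\mu\int_\Pi h\,d\alpha\le(1-c_1)\int_{\partial\Pi}h\,dl.\]
\end{lem}

\begin{proof}
Let $B(h)$ be the integral of $h$ over the four sides parallel to the axes, which we call the long sides. We prove the inequality with $B(h)$ on the right.

Let $\rho$ be small but at least $10\eps$. We claim that the integral of $h$ over the points within distance $\rho$ of the boundary of $[0,a]\times[0,1]$ is at most $C\rho B(h)$. Near each of the two removed corners, sweep this region by chords parallel to the short side there. These have length $O(\rho)$ and end on long sides, and on each of them $h$ is at most the sum of its values at the two ends. Elsewhere, project from the centre onto the long sides and use that $h$ increases along rays. This proves the claim.

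Suppose the lemma is false. Then there are $\eps_j\to0$ and $h_j$ with $B(h_j)=1$ and $\liminf2\mu_j\int h_j\ge1$. We may assume $a_j\to a$, so that $2\mu_j\to2+2/a$. For a convex function $\phi$ on $[0,w]$ one has
\[\phi(0)+\phi(w)=\frac2w\int_0^w\phi+\frac1w\int_0^w z(w-z)\phi''.\]
Apply this on the vertical segments with $\rho\le\alpha_1\le a_j-\rho$ and on the horizontal segments with $\rho\le\alpha_2\le1-\rho$. Together with the claim it gives
\[1\ \ge\ (2+2/a_j)\int h_j\,d\alpha-C\rho+R_j,\]
where $R_j\ge0$ collects the terms involving $\partial_1^2h_j$ and $\partial_2^2h_j$. So the $h_j$ are bounded in $L^1$, and a subsequence converges locally uniformly in the open rectangle to a convex function $h$. By the claim $\int h=\lim\int h_j>0$.

On the other hand $\limsup R_j\le C\rho$ for every $\rho$, so $\partial_1^2h=\partial_2^2h=0$. A convex function with this property is affine. Being non-negative and zero at the centre, $h$ vanishes, which is a contradiction.
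\end{proof}

\chapter{Destabilising valuations on del Pezzo surfaces}\label{sec:arc}

We now construct the arc. Let
\[F^s(L)=\int_{\partial\Pi(s)}\alpha\,dl-2\mu\int_{\Pi(s)}\alpha\,d\alpha\ \in\ \RR^2,\]
so that $|\Pi|\,\cL(\ell)=-\ell(F^s(L))$ for a linear function $\ell$. Moments may be taken about any point. About its centre the rectangle contributes nothing, and adding the contributions of the two removed corners gives
\begin{equation}\label{eq:futaki}
F^s(L)=\frac D2\,(a,1)+\Big(\frac{m\eps^2}2-\frac{\mu b^3}3\Big)(1,1)-\kappa\,(s,t),
\end{equation}
where
\[D=m\eps(1-\mu\eps)-b(1-\mu b),\qquad\kappa=m\eps^2\Big(\frac12-\frac{\mu\eps}3\Big)>0.\]
Only the last term of \eqref{eq:futaki} depends on $s$.

\begin{lem}\label{lem:arc}
For small $\eps$ there is a continuous semialgebraic arc $L(s)$ in the plane \eqref{eq:plane}, defined for $s\ge s_\infty$ close to $s_\infty$, such that $F^s(L(s))=0$ and $F^s$ is a local diffeomorphism at $L(s)$. Along the arc $b=m\eps+O(\eps^2)$.
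\end{lem}

\begin{proof}
Write $b=m\eps-\eps^2w$. Then $\eps^{-2}F^s$ is a rational function of $(a,w,s,\eps)$ that is regular at $\eps=0$. Its value there is
\[\Big(a\theta-\frac m2(s-1),\ \theta-\frac m2(t-1)\Big),\qquad\text{where }\ 2\theta=w+(m^2-m)(1+1/a).\]
At $s=s_\infty$ we have $t-1=1/r_\infty$. So this vector vanishes for $\theta=m/(2r_\infty)$ and $a=r_\infty^2$, which lies between $1/2$ and $8$. Its Jacobian with respect to $(a,\theta)$ is $\theta\ne0$, and the implicit function theorem applies.
\end{proof}

Fix a rational $\eps$ small enough for Lemmas \ref{lem:coercive} and \ref{lem:arc}. Let $v_k$ be minus the $r_k$-degree. This is a divisorial valuation, centred at the point where $E_0$ meets the line $\{y=\infty\}$.

\begin{prop}\label{prop:unstable}
If $s_{k+1}<s<s_k$ then $\beta(\delta_{v_k})<0$ for the class $L(s)$.
\end{prop}

\begin{proof}
For rational $L$, filter $H^0(NL)$ by minus the $r_k$-degree (we suppress the factor needed to make the weights integral). By Corollary \ref{cor:polygon} the leading monomials form a finitely generated semigroup, so this is a test configuration. Its Monge--Amp\`ere measure is $\delta_{v_k}$, and $G_N(\alpha)=-\alpha_1-r_k\alpha_2$. So (K2) and \eqref{eq:EM} give
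\[|\Pi|\,\beta(\delta_{v_k})\le F_1+r_kF_2,\qquad\text{where }(F_1,F_2)=F^{s_k}(L).\]
By continuity this also holds for real $L$. At $L=L(s)$ we have $F^{s_k}=\kappa\,(s-s_k,\,t-t_k)$ by \eqref{eq:futaki}. Using \eqref{eq:next},
\[F_1+r_kF_2=\kappa\,(s-s_k)\Big(1-\frac{m\,r_k}{s\,s_k}\Big)=\frac\kappa s\,(s-s_k)(s-s_{k+1})<0.\qedhere\]
\end{proof}

We also record that, near the arc, a test configuration which comes close to destabilising has an almost linear concave transform.

\begin{lem}\label{lem:limit}
Let $L_j\to L(s)$ be rational classes in the plane \eqref{eq:plane}, and let $s_{k_j}\to s$. Let $\cF_j$ be test configurations for $L_j$ such that $J(\cF_j)$ has a positive limit and $\limsup\DF(\cF_j)\le0$, and let $f_j$ be their concave transforms on $\Pi_j=\Pi(s_{k_j})$. After adding constants and passing to a subsequence we can write $f_j=\ell_j-h_j$, where
\begin{enumerate}
\item the $\ell_j$ are linear, converge to some $\ell\ne0$, and satisfy $\cL(\ell_j)\le\DF(\cF_j)$;
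\item $h_j\ge0$, and the integrals of $h_j$ over $\Pi_j$ and over $\partial\Pi_j$ tend to zero.
\end{enumerate}
\end{lem}

\begin{proof}
Add a constant to $f_j$ so that it has a linear supporting function $\ell_j$ at the centre of the rectangle. The maximum of $f_j$ minus its mean is $J(\cF_j)$, so by concavity the $\ell_j$ are bounded. Proposition \ref{prop:lower} and Lemma \ref{lem:coercive} give
\[\DF(\cF_j)\ \ge\ \cL(\ell_j)+\frac{c_1}{|\Pi_j|}\int_{\partial\Pi_j}h_j\,dl.\]
Since $F^s(L(s))=0$ we have $\cL(\ell_j)\to0$. Hence the boundary integral of $h_j$ tends to zero, and so does the interior integral by Lemma \ref{lem:coercive}. If $\ell$ were zero then $J(\cF_j)$ would tend to zero.
\end{proof}

All the quantities in this lemma are homogeneous in the weights, so we are free to rescale a test configuration by a positive real number.

\chapter{Stable polarisations on del Pezzo surfaces}\label{sec:stable}

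This section proves the following, which is the harder half of Theorem \ref{thm:cubic}.

\begin{thm}\label{thm:stable}
For all large $k$ there is an open subset of the plane \eqref{eq:plane}, containing $L(s_k)$ in its closure, all of whose rational points are uniformly K-stable.
\end{thm}

We apply Lemma \ref{lem:limit} with $k_j=k$ fixed. The plan is to confine the limit $\ell$ to a sector of angle less than $\pi$, and then to perturb $L(s_k)$ so that $\cL$ is positive on that sector. Two arguments are needed. The first uses the smoothness of $X$ to exclude directions close to $\alpha_1+r_k\alpha_2$. The second uses the curve $C_k$ to exclude an open half-plane that has this direction on its boundary.

\begin{lem}\label{lem:direction}
For large $k$ there is an open cone of linear functions, containing $\alpha_1+r_k\alpha_2$, in which $\ell$ never lies.
\end{lem}

\begin{proof}
First consider the polygon $\Pi(s_\infty)$ of the class $L(s_\infty)$. The function $\ell_\infty=\alpha_1+r_\infty\alpha_2$ is constant along the cut, which has mass zero, and takes its minimum there. Let $c$ be a rational number exceeding this minimum by a small amount $\rho$, and put $\phi=\max(c-\ell_\infty,0)$. The boundary integral of $\phi$ is at most a constant times $\rho^2$, and its interior integral is at least a constant times $\eps\rho^2$. Hence
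\[\cL(\ell_\infty\wedge c)\ <\ \frac{C_1}{|\Pi|}\int_\Pi\phi\,d\alpha\]
with $C_1$ independent of $\rho$. Choose $\delta\in(0,1)$ with $c_0\delta^{-1/2}-C_0>C_1$, where the constants are those of Lemma \ref{lem:small}. Then fix $\rho$ so that $\{\ell_\infty\le c\}$ occupies less than a fraction $\delta$ of the area.

These two strict inequalities persist on the polygon $\Pi(s_k)$ of $L(s_k)$ for large $k$, and for all linear functions in a fixed neighbourhood of $\ell_\infty$. For large $k$ that neighbourhood contains $\alpha_1+r_k\alpha_2$.

Suppose that, after rescaling, $\ell$ lies in this neighbourhood. For large $j$ we may apply Lemma \ref{lem:small} to a shift of $\cF_j\wedge c$. By Lemma \ref{lem:limit}(2), the numbers $J(\cF_j\wedge c)$ converge to the mean of $\max(c-\ell,0)$, and $\cL(f_j\wedge c)\to\cL(\ell\wedge c)$. Therefore
\[\liminf\big(\DF(\cF_j\wedge c)-\cL(f_j\wedge c)\big)>0.\]
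But $\cL(f_j)\to0$ and $\limsup\DF(\cF_j)\le0$. This contradicts Proposition \ref{prop:lower}.
\end{proof}

\begin{lem}\label{lem:halfplane}
We always have $\ell(r_k,-1)\ge0$.
\end{lem}

\begin{proof}
Write $r_k=p/q$ in lowest terms and let $\zeta=x^py^{-q}$. In this proof, degree means $q$ times the $r_k$-degree. Choose a Laurent monomial $\xi$ of degree one, and write monomials as $\xi^\tau\zeta^\rho$. We use $(\tau,\rho)$ as coordinates on $\Pi$. A leading form of degree $\tau$ is $\xi^\tau\psi(\zeta)$ for a Laurent polynomial $\psi$, and its leading exponent in the $k$th order is $(\tau,\ord_0\psi)$. We have to show that $\partial\ell/\partial\rho\ge0$.

By Lemma \ref{lem:curves}, the leading term of $C_k$ changes from a power of $y$ to a power of $x$ as $r$ crosses $r_k$. So its leading form for $r=r_k$ is not a monomial, and vanishes at some $\zeta_0\in\CC^*$.

\smallskip\noindent\emph{Step 1: two convex functions.}
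Let $\cF$ be a test configuration with concave transform $f$. Let $W(N,\tau,\lambda)$ be the space of those $\psi$ that come from leading forms of degree $\tau$ of elements of $\cF^\lambda H^0(NL)$, together with zero. These spaces are multiplicative. For such a space $W\ne0$, let $\ord_zW$ be the least order at $z\in\PP^1$ of its elements, and put
\[U(W)=\ord_{\zeta_0}W,\qquad V(W)=\sum_{z\ne0,\zeta_0}\ord_zW.\]
Both are subadditive in $(N,\tau,\lambda)$. So the limits of $N^{-1}U$ and $N^{-1}V$ on $W(N,N\tau,N\lambda)$ define convex functions $U(\tau,\lambda)$ and $V(\tau,\lambda)$ on the interior of $\{\lambda\le\max_\rho f(\tau,\rho)\}$. We claim that
\begin{equation}\label{eq:sum}
U(\tau,\lambda)+V(\tau,\lambda)=-\max\{\rho:f(\tau,\rho)\ge\lambda\}.
\end{equation}

A principal divisor has degree zero, so every non-zero $\psi\in W$ has $\ord_0\psi\le-U(W)-V(W)$. This gives one inequality. For the other, take $(\tau,\lambda)$ rational and $N$ large. There are two fixed sections whose leading forms are monomials with ratio $\zeta$. Multiplying by these shows that $W=W(N,N\tau,N\lambda)$ contains two elements with ratio $\zeta$, so $W$ maps $\PP^1$ birationally onto its image. Its $M$th power therefore has bounded codimension in the complete linear series with the same fixed part. So it contains an element with $\ord_0\ge-M(U(W)+V(W))-O(1)$. This proves \eqref{eq:sum}.

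Using all of $H^0(NL)$ in place of $\cF^\lambda$ gives functions $U_0(\tau)\le U$ and $V_0(\tau)\le V$. They satisfy $U_0+V_0=-\rho_+$, where $\rho=\rho_+(\tau)$ is the upper boundary of $\Pi$.

\smallskip\noindent\emph{Step 2: the function $U_0$.}
If $\tau$ is larger than the degrees of both ends of the cut, the sections constructed in Corollary \ref{cor:polygon} have monomial leading forms, and $U_0(\tau)=0$. For smaller $\tau$, every element of $I^{N\eps}$ of degree $N\tau$ is a section of $NL$. So $U_0$ does not depend on $a$ or $b$.

Next we show that $U_0$ is positive near the smallest value of $\tau$ on $\Pi$. By \eqref{eq:next} we have $r_kt_k=s_{k+1}<s_k$, so this value is attained only at the vertex $(0,\eps t_k)$. Choose $N_0$ so that $N_0\Pi$ is a lattice polygon and Corollary \ref{cor:polygon} applies. Take a basis of $H^0(N_0L)$ with distinct leading exponents, in which the element belonging to this vertex is a power of $C_k$. Every lattice point of $MN_0\Pi$ is a sum of $M$ lattice points of $N_0\Pi$. So every leading form in $H^0(MN_0L)$ is a combination of products of $M$ leading forms of basis elements. If its degree divided by $MN_0$ is close to the minimum, then at least half of the factors in each product belong to the vertex. These factors vanish at $\zeta_0$, so $U_0>0$ there. In particular $U_0$ is not affine.

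\smallskip\noindent\emph{Step 3: passing to the limit.}
Suppose that $\partial\ell/\partial\rho<0$. The functions $U,V$ of the $\cF_j$ are bounded below by $U_0,V_0$, and their sum is bounded. So a subsequence converges to convex functions, still denoted $U,V$, that satisfy \eqref{eq:sum} with $f=\ell$. Their domain is divided into two connected regions by the curve $\lambda=\ell(\tau,\rho_+(\tau))$.

Below this curve $U+V=U_0+V_0$, and so $U=U_0$. Above it $U+V$ is affine. Since $U$ and $V$ are convex, $U$ is then affine there. Restricting to the curve, we find constants with
\[U_0(\tau)=e_0+e_1\tau+e_2\,\rho_+(\tau)\quad\text{for all }\tau.\]
Now $\rho_+$ has a corner at the vertex $(a,0)$ of $\Pi$, and $U_0$ vanishes near the corresponding value of $\tau$. Thus $e_2=0$ and $U_0$ is affine, contrary to Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
The half-plane of Lemma \ref{lem:halfplane} has $\alpha_1+r_k\alpha_2$ on its boundary. Removing the open cone of Lemma \ref{lem:direction} leaves a set contained in a closed sector $\Sigma$ of angle less than $\pi$. Choose a closed arc $\Theta$ of unit vectors, with non-empty interior, such that $\ell(e)<0$ for all $e\in\Theta$ and all non-zero $\ell\in\Sigma$.

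Write $F=F^{s_k}$. We claim that a rational $L$ sufficiently close to $L(s_k)$, with $F(L)\neq0$ and $F(L)/|F(L)|\in\Theta$, is uniformly K-stable. This suffices, because $F$ is a local diffeomorphism.

If the claim fails there are such classes $L_j\to L(s_k)$, and test configurations with $J(\cF_j)=1$ and $\DF(\cF_j)\le|F(L_j)|/j$. We may assume that $F(L_j)/|F(L_j)|\to e\in\Theta$. Lemma \ref{lem:limit} gives a non-zero limit $\ell$, which lies in $\Sigma$, and
\[-\ell_j(F(L_j))=|\Pi_j|\,\cL(\ell_j)\le|\Pi_j|\,|F(L_j)|/j.\]
Dividing by $|F(L_j)|$ and taking the limit gives $\ell(e)\ge0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
By Remark \ref{rmk:every} we may take $m=4$. Put $L_u=L(2+2u)$, so that $L_{1/k}=L(s_k)$, and take $u_0$ small. Part (2) is Proposition \ref{prop:unstable}. Part (1) follows from Theorem \ref{thm:stable} and (K3) when $u=1/k$, and by taking a limit when $u=0$.

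Suppose a semialgebraic set had one of the three stated sets as its rational points. Intersect it with the plane \eqref{eq:plane}, and take the closure of the interior of the result. This contains $L_{1/k}$ for all large $k$, because a semialgebraic set that is dense in an open set contains a dense open subset of it. It contains no K-unstable $L_u$, because instability is an open condition. So it meets the arc in a countably infinite semialgebraic set, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:blowups}]
The surface $X'$ is the blowup of a smooth cubic $X$ at a finite, possibly empty, set of points lying on no line. By Arezzo--Pacard \cite{AP}, the pullback of a cscK class on $X$ is a limit of cscK classes on $X'$. Hence so is the pullback of $L_u$ in case (1) of Theorem \ref{thm:cubic}.

In case (2) we have $\beta(\delta_{v_k})<0$ on $X$ for some $k$. The exceptional curves of $X'\to X$ miss the centre of $v_k$, and are orthogonal to $L_u$ and to the classes $P_t$. So formula \eqref{eq:eg} gives the same value on $X'$ as on $X$. This formula is continuous on the cone of nef and big classes, so all ample classes on $X'$ near $L_u$ are K-unstable.

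Thus the closure of either cone meets the arc in a countably infinite set, and no such set is definable in an o-minimal structure.
\end{proof}

\chapter{Stability with respect to an irrational class}\label{sec:two}

For a real ample class $L$, a test configuration means a normal blowup $\mathcal X$ of $X\times\PP^1$ along a $\CC^*$-invariant ideal supported over $0$, together with a relatively nef real class that differs from $L$ by a divisor supported over $0$. Both $\DF$ and $J$ are given by intersection numbers and depend continuously on the class. We say that $L$ is \emph{K-stable} if $\DF>0$ whenever $J>0$ (compare \cite{DR,SD1}).

\begin{proof}[Proof of Theorem \ref{thm:two}]
Take $m=5$ and $L=L(s_\infty)$. By Proposition \ref{prop:unstable} this class is a limit of K-unstable classes, so by (K4) it contains no cscK metric.

Suppose that some test configuration for $L$ has $\DF\le0$ and $J>0$. Keeping $\mathcal X$ fixed, approximate its class by rational relatively ample classes whose restrictions $L_j$ to $X$ lie in the plane \eqref{eq:plane}. Apply Lemma \ref{lem:limit} with $k_j\to\infty$. It shows that their Duistermaat--Heckman measures, normalised to have mass $L_j^2/2$, converge up to translation to the pushforward of area on $\Pi=\Pi(s_\infty)$ by a non-zero linear function $\ell$.

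Now apply the Duistermaat--Heckman formula to equivariant resolutions of the components of the central fibre. Apart from atoms, each of the approximating measures has a piecewise affine density. The number of pieces and atoms is bounded, and the slopes belong to a finite set of rational numbers that depends only on $\mathcal X$. So the density of $\ell_*d\alpha$ has rational slopes. We show that this is impossible.

The sides of $\Pi$ have four directions, with slopes $0$, $\infty$, $-1$ and $-1/r_\infty$. Their cross-ratio is irrational. Choose a linear function $\ell'$ with $d\ell\wedge d\ell'=d\alpha$, and give the direction $e$ the projective coordinate $\chi(e)=\ell'(e)/\ell(e)$. Call $e$ \emph{level} if $\ell(e)=0$, and call two other directions \emph{linked} if $\chi(e)-\chi(e')\in\QQ$. Linking is an equivalence relation. If a level line of $\ell$ crosses the interiors of two sides then their directions are linked, because $\pm(\chi(e)-\chi(e'))$ is the slope of the density there. It is enough to show that all the non-level directions are linked, for then the cross-ratio is rational.

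Since $b=5\eps+O(\eps^2)$, both intercepts $\eps s$ and $\eps t$ of the cut are less than $b$. So the two horizontal sides have different lengths, as do the two vertical sides. It follows that each non-level direction is linked to a different one. Thus the only case to exclude is that no direction is level and the four fall into two linked pairs.

In that case there are four vertices at which the adjacent sides are not linked. Each of them must share its level line with another of them. So the four vertices lie in pairs on two parallel chords, neither of which is a side. If the cut is linked to the horizontal or to the vertical direction, each way of joining the four vertices by disjoint chords uses a side. If it is linked to the direction of slope $-1$, the chords must join $(\eps s,0)$ to $(a,1-b)$ and $(0,\eps t)$ to $(a-b,1)$. These are not parallel, since
\[(a-\eps s)(1-\eps t)>(a-b)(1-b).\]
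This contradiction shows that $L$ is K-stable.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AP} C. Arezzo and F. Pacard, Blowing up and desingularizing constant scalar curvature K\"ahler manifolds, \emph{Acta Math.} 196 (2006).
\bibitem{BC} S. Boucksom and H. Chen, Okounkov bodies of filtered linear series, \emph{Compos. Math.} 147 (2011).
\bibitem{BHJ} S. Boucksom, T. Hisamoto and M. Jonsson, Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs, \emph{Ann. Inst. Fourier} 67 (2017).
\bibitem{BJ2} S. Boucksom and M. Jonsson, A non-Archimedean approach to K-stability, II: divisorial stability and openness, arXiv:2206.09492.
\bibitem{BJ3} S. Boucksom and M. Jonsson, On the Yau--Tian--Donaldson conjecture for weighted cscK metrics, arXiv:2509.15016.
\bibitem{CM1} I. Cheltsov and J. Martinez-Garcia, Stable polarized del Pezzo surfaces, \emph{Int. Math. Res. Not.} (2020).
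\bibitem{CM2} I. Cheltsov and J. Martinez-Garcia, Unstable polarized del Pezzo surfaces, \emph{Trans. Amer. Math. Soc.} 372 (2019).
\bibitem{CHMP} D. Cristofaro-Gardiner, T. Holm, A. Mandini and A. R. Pires, On infinite staircases in toric symplectic four-manifolds, preprint (2020).
\bibitem{DZ} T. Darvas and K. Zhang, A YTD correspondence for constant scalar curvature metrics, arXiv:2509.15173.
\bibitem{De} R. Dervan, Alpha invariants and K-stability for general polarizations of Fano varieties, \emph{Int. Math. Res. Not.} (2015).
\bibitem{DR} R. Dervan and J. Ross, K-stability for K\"ahler manifolds, \emph{Math. Res. Lett.} 24 (2017).
\bibitem{Do} S. K. Donaldson, Scalar curvature and stability of toric varieties, \emph{J. Differential Geom.} 62 (2002).
\bibitem{FZ} S. Fomin and A. Zelevinsky, The Laurent phenomenon, \emph{Adv. in Appl. Math.} 28 (2002).
\bibitem{HP} P. Hacking and Y. Prokhorov, Smoothable del Pezzo surfaces with quotient singularities, \emph{Compos. Math.} 146 (2010).
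\bibitem{JSS} W. Jian, Y. Shi and J. Song, A remark on constant scalar curvature K\"ahler metrics on minimal models, \emph{Proc. Amer. Math. Soc.} 147 (2019).
\bibitem{LS} C. LeBrun and S. Simanca, Extremal K\"ahler metrics and complex deformation theory, \emph{Geom. Funct. Anal.} 4 (1994).
\bibitem{Li} C. Li, Geodesic rays and stability in the cscK problem, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).
\bibitem{Liu} J. Liu, Disproof of the Yau--Tian--Donaldson conjecture, preprint (2026).
\bibitem{LXZ} Y. Liu, C. Xu and Z. Zhuang, Finite generation for valuations computing stability thresholds and applications to K-stability, \emph{Ann. of Math.} 196 (2022).
\bibitem{LZ} Y. Liu and C. Zhou, Non-proportional wall crossing for K-stability, preprint (2024).
\bibitem{MS} D. McDuff and F. Schlenk, The embedding capacity of 4-dimensional symplectic ellipsoids, \emph{Ann. of Math.} 175 (2012).
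\bibitem{MW} P. Mesquita-Piccione and D. Witt Nystr\"om, A transcendental non-Archimedean Calabi--Yau theorem with applications to the cscK problem, arXiv:2509.09442.
\bibitem{PR} D. Panov and J. Ross, Slope stability and exceptional divisors of high genus, \emph{Math. Ann.} 343 (2009).
\bibitem{ST} L. M. Sektnan and C. Tipler, Analytic K-semistability and local wall-crossing, preprint (2022).
\bibitem{SD1} Z. Sj\"ostr\"om Dyrefelt, K-semistability of cscK manifolds with transcendental cohomology class, \emph{J. Geom. Anal.} 28 (2018).
\bibitem{SD2} Z. Sj\"ostr\"om Dyrefelt, Existence of cscK metrics on smooth minimal models, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 23 (2022).
\bibitem{Sz} G. Sz\'ekelyhidi, Filtrations and test-configurations, with an appendix by S. Boucksom, \emph{Math. Ann.} 362 (2015).
\bibitem{TZ} G. Tian and K. Zhang, On the geometry of K-semistable manifolds, arXiv:2612.01921.
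\bibitem{Tr} A. Trusiani, A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations, arXiv:2605.30063.
\bibitem{WN} D. Witt Nystr\"om, Test configurations and Okounkov bodies, \emph{Compos. Math.} 148 (2012).
\bibitem{ZZ} J. Zhang and K. Zhou, Noncollapsed cscK surfaces and K-stability via special test configurations, arXiv:2612.23416.
\end{thebibliography}
\end{document}
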